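\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SL}{SL}

\title{Explicit SoS lower bounds from quasirandom hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We build, in deterministic polynomial time, bounded-degree hypergraphs that are
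quasirandom although $n^{\Omega(1)}$ levels of the Sum-of-Squares hierarchy cannot
rule out a perfect linear coloring of them. They give explicit integrality gaps at
polynomially many levels for Densest $k$-Subgraph (every constant factor), Maximum
Balanced Biclique (a polynomial factor) and Minimum Bisection (a constant factor).
To our knowledge, all earlier gaps for these problems at polynomially many levels
used random instances.

The construction starts from the Ramanujan graph formed by the supersingular curves
on a Hilbert modular surface. The lower bound comes from the girth of this graph.
Quasirandomness comes from a dimension count involving modular forms.
\end{abstract}

\section{Introduction}

Which lower bounds for the Sum-of-Squares (SoS) hierarchy need random instances?
Dinur, Filmus, Harsha and Tulsiani~\cite{DFHT} gave explicit 3XOR instances with a
constant gap for $\Omega(\sqrt{\log n})$ levels, and Hopkins and Lin~\cite{HL}
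reached $\Omega(n)$ levels. Reductions carry these gaps to many problems that are
NP-hard to approximate~\cite{Tul}. A second group of lower bounds uses more about a
random instance than its unsatisfiability. It uses that the hypergraph is
\emph{quasirandom}: all large vertex sets span the expected number of hyperedges. We
make lower bounds of this kind explicit. Throughout, \emph{explicit} means
constructible in deterministic polynomial time once the constants are fixed.

\begin{theorem}\label{thm:hypergraph}
For every $\eps>0$ there are a prime $p\ge7$, a constant $\gamma>0$, and an explicit
infinite family of bounded-degree $3$-uniform hypergraphs, with $n$ vertices and
ordered hyperedges, such that:
\begin{itemize}
\item For all vertex sets $S_1,S_2,S_3$, the fraction of hyperedges in
$S_1\times S_2\times S_3$ is within $\eps$ of $|S_1||S_2||S_3|/n^3$.
\item $n^\gamma$ levels of SoS cannot refute that the vertices have a coloring $\chi$
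by $\F_p$, with classes of equal size, in which every hyperedge $(v_1,v_2,v_3)$
satisfies $\chi(v_1)+\chi(v_2)=\chi(v_3)$.
\end{itemize}
\end{theorem}

The two items are far apart. Under such a coloring the middle third of $\F_p$ would be
an independent set of density at least $1/4$, while the first item bounds that density
by $\eps^{1/3}$. Hypergraphs of higher uniformity from the same construction give the
following.

\begin{theorem}\label{thm:gaps}
There are explicit infinite families of $n$-vertex graphs on which $n^{\Omega(1)}$
levels of SoS have integrality gap
\begin{enumerate}
\item at least $C$ for Densest $k$-Subgraph, for any given constant $C$ (the exponent
of $n$ depends on $C$);
\item $n^{\Omega(1)}$ for Maximum Balanced Biclique;
\item $1+\Omega(1)$ for Minimum Bisection.
\end{enumerate}
\end{theorem}

\paragraph{Quasirandom instances from modular surfaces.}
The hypergraph is glued from many copies of one finite $\F_p$-vector space, which we
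call \emph{lines}. Hyperedges are additive patterns, such as $(\phi,\psi,\phi+\psi)$,
inside a line. The line is cut into small subspaces, called \emph{points}, and each
point is shared with other lines. Since the points cover the line, a function with a
large Fourier coefficient on a line has matching large coefficients on many of its
points. So a failure of quasirandomness yields a \emph{nonzero} approximate solution to
a homogeneous linear system, with one vector equation for each incidence of a point
with a line.

Completeness is easy to arrange. Any two points of a line are linearly independent,
and the incidence graph has logarithmic girth. Thus no small set of equations is
dependent, and SoS cannot refute the system, even after we add any right-hand side.

This choice removes the known route to explicit soundness. In~\cite{DFHT,HL} the
right-hand side is a cocycle, and the proof that it is far from every coboundary uses
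short dependencies among the equations. Our incidence equations have none, so we count
dimensions instead. Suppose that a code on the incidences has constant rate, but tiny
rate around each point and each line. Multiplying an approximate solution by codewords
then expresses \emph{every} vector supported on most of the satisfied equations as a
sum of local codewords. Local codewords span a small space, so few equations are
satisfied. Counting parity checks cannot produce such a code. We obtain it by
evaluating Hilbert modular forms at superspecial points.

\paragraph{Relation to earlier work.}
Feige~\cite{Feige} derived hardness of the three problems in Theorem~\ref{thm:gaps}
from random 3SAT, and Alon et al.~\cite{AAMMW} amplified the Densest $k$-Subgraph gap
to any constant under a stronger assumption. SoS gaps on random instances are
in~\cite{BCGVZ,GSZ}. The worst-case substitute for a random instance is Khot's
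quasirandom PCP~\cite{Khot}, and Manurangsi~\cite{Man} has a different reduction for
Densest $k$-Subgraph. Both reductions take subexponential time. An output of size $n$
comes from an input with $\operatorname{polylog}n$ variables, so applied to the
explicit instances of~\cite{DFHT,HL,GK} they could give only polylogarithmically many
levels. Theorem~\ref{thm:hypergraph} can be read as an explicit quasirandom PCP for SoS
of polynomial size.

Several ingredients are borrowed. Decoding Hadamard tables along lines follows
Khot~\cite{Khot}. Section~\ref{sec:gaps} adapts the reductions
of~\cite{Feige,AAMMW,Khot}, with the test of Samorodnitsky and Trevisan~\cite{ST} and
derandomized graph products~\cite{AFWZ}. Multiplying by an auxiliary code and counting
dimensions goes back to Smolensky~\cite{Smo}, error-locating pairs~\cite{Pel} and
interleaved decoding~\cite{BKY}. B{\l}asiok et al.~\cite{BLRS} and Hair and
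Sahai~\cite{HS} recently used related algebra to solve noisy XOR on expanders. Tanner
codes with low local rate are studied in~\cite{DLZ,KT,Mult}, and codes from modular
varieties in~\cite{TVZ,Maeda}. The geometric facts we quote are collected in
Section~\ref{sec:surface}.

\paragraph{Open directions.}
Our instances still fall short of random ones in three respects.
\begin{description}
\item[Number of levels] Girth gives only a small exponent $\gamma$. Can an explicit
quasirandom hypergraph fool $\Omega(n)$ levels?
\item[Size of the gap] Random instances give a polynomial gap for Densest
$k$-Subgraph~\cite{BCGVZ}. We obtain only an arbitrary constant.
\item[Nonlinear predicates] Our colorings are linear. Is there an explicit analog for
every predicate that supports a pairwise independent distribution?
\end{description}

\section{Preliminaries}

\subsection{The Sum-of-Squares hierarchy}\label{sec:sos}

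Consider a finite set of nodes, each taking a label in a finite set. A
\emph{level-$d$ pseudo-distribution} is a linear functional $\pE$ on the span of the
complex functions of at most $2d$ labels, such that $\pE\,1=1$ and $\pE|g|^2\ge0$ for
all $g$ in the span of the functions of at most $d$ labels. Its marginal on any $d$
nodes is a probability distribution. For Boolean labels this is a solution to $d$
levels of SoS. It satisfies a polynomial constraint $P=0$ if $\pE[Pg]=0$ whenever
$\deg P+\deg g\le2d$.

Now let the labels lie in $\F_p$-vector spaces, and take a system of vector-valued
affine equations indexed by $e$. A \emph{combination} $h=(h_e)$ applies a linear
functional $h_e$ to each equation and adds the results. This gives a scalar equation
$\partial h=b(h)$, where $\partial h$ is a linear form in the labels. Write $|h|$ for
the number of nonzero $h_e$, and $|\alpha|$ for the number of nodes on which a form
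$\alpha$ depends. The next lemma is a version of the standard argument
of~\cite{BW,Gri,Sch}. It is proved in Appendix~\ref{app:sos}.

\begin{lemma}\label{lem:sos}
Suppose that $|\partial h|\ge|h|/12$ whenever $|h|\le\kappa$, and let
$d=\lfloor\kappa/48\rfloor$. There is a level-$d$ pseudo-distribution whose marginal on
any $d$ nodes satisfies, with probability $1$, all equations involving only those nodes.
\end{lemma}

We transfer this pseudo-distribution to other problems by substitution. If each new
Boolean variable is a function of at most $T$ labels, we get a solution of level
$\Omega(d/T)$ in the new variables. It satisfies every polynomial identity that holds
for all labelings. It also sets to zero any product of literals that is forced to
vanish by the equations among its own nodes and at most one further node.

\subsection{Graphs and characters}

If a $\Delta$-regular bipartite graph with $n$ vertices on each side has second singular
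value at most $\lambda$, then sets of sizes $x,y$ on opposite sides span at most
$\Delta xy/n+\lambda\sqrt{xy}$ edges. For every $\lambda>0$ there are explicit
constant-degree regular graphs of every size with normalized second singular value at
most $\lambda$. In such a graph, a random walk with $T$ vertices stays inside a set of
density $x$ with probability at most $(x+\lambda)^T$. See~\cite{HLW}. A graph with
average degree $\delta\ge2$ and girth $g$ has at least
$(\delta-1)^{\lfloor(g-1)/2\rfloor}$ vertices~\cite{AHL}.

Let $\zeta=e^{2\pi i/p}$. For a function $g$ on a finite $\F_p$-vector space and a
linear functional $\xi$, put $\hat g(\xi)=\E_\phi g(\phi)\zeta^{-\xi(\phi)}$. By
Parseval and Cauchy--Schwarz, any functions $g',g''$ bounded by $1$ satisfy
\begin{equation}\label{eq:cut}
\Big|\E_{\phi,\psi}g(\phi+\psi)g'(\phi)g''(\psi)\Big|\le\max_\xi|\hat g(\xi)|.
\end{equation}
For a power $Q$ of $p$, the map $\Tr\colon\F_Q\to\F_p$ is the trace. The adjoint $M^*$
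of an $\F_p$-linear map $M$ on $\F_Q$ is defined by $\Tr(a\cdot Mx)=\Tr(M^*a\cdot x)$.

\subsection{Hilbert modular surfaces}\label{sec:surface}

Let $F=\Q(\sqrt5)$, with ring of integers $\cO$. Let $p>5$ be a prime with
$p\equiv\pm2\pmod5$, so that $p$ is inert in $F$. For $N\ge3$ coprime to $5p$, let $Y_N$
be the moduli space over $\overline\F_p$ of principally polarized abelian surfaces with
multiplication by $\cO$ and symplectic level-$N$ structure. Let $X_N$ be a smooth
projective toroidal compactification, $K_X$ its canonical class, and $\omega$ the
determinant of the Hodge bundle. We use only the following known properties.

\begin{fact}\label{fact:surface}\leavevmode
\begin{enumerate}
\item[(a)] \textbf{Global structure}~\cite{Rap,Chai,vdG}. The surface $X_N$ is
connected, $K_X\cdot\omega=2\omega^2$, and $\chi(\cO_{X_N})\ge1$.
\item[(b)] \textbf{Local structure}~\cite{BG,GO,TX}. The Hasse invariant is a section of
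$\omega^{p-1}$ whose divisor $Z=Z_1+Z_2$ is reduced and lies in $Y_N$. Each $Z_i$ is a
disjoint union of smooth rational curves of self-intersection $-2p$. Each of these
curves meets the other family transversally in $p^2+1$ points.
\item[(c)] \textbf{The graph}~\cite{Sta,RZ,TX}. Let $G_N$ be the bipartite graph whose
vertices are these curves and whose edges are their crossing points. Let $\mathcal B$ be
a maximal order in the quaternion algebra over $F$ ramified exactly at the two real
places. Let $\Gamma_N$ consist of the norm-one elements of $\mathcal B[1/p]$ congruent
to $1$ modulo $N$. Then $G_N$ is the quotient of the Bruhat--Tits tree of
$\SL_2(F\otimes\Q_p)$ by $\Gamma_N$.
\item[(d)] \textbf{Covers}~\cite{Rap}. For a prime $q\nmid15p$, the map $Y_{3q}\to Y_3$
is an \'etale Galois cover with group $\SL_2(\cO/q)$. It pulls back $\omega$ to $\omega$
and $Z$ to $Z$.
\end{enumerate}
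\end{fact}

In (a), the equality holds because $K_X+D\sim2\omega$ for the boundary divisor $D$, on
which $\omega$ is trivial. The inequality holds because $X_N$ lifts to a Hilbert modular
surface in characteristic zero, which has irregularity zero.

\section{Main result}\label{sec:main}

Both theorems of the introduction follow from the one below. For a power $Q$ of $p$,
write
\[
A=\F_Q\times\F_Q\times\F_p,\qquad A'=\{(a,b,s)\in A: a\ne0\}.
\]

\begin{theorem}\label{thm:main}
For every $\eps>0$ there are a prime $p\ge\max(27,1/\eps)$, a power $Q$ of $p$, a
constant $\gamma>0$, and an explicit infinite family of the following structures. There
is a bipartite graph between a set $W$ of $n$ lines, each of degree $Q$, and a set $U$
of points, each of degree $p^2$. There is a vertex set $V=U\times\F_Q^*\times\F_p$. For
each line $w$ there is a bijection $\iota_w$ from $A'$ to the vertices that lie over
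the points of $w$. Moreover:
\begin{itemize}
\item \textup{(Soundness)} Let $f\colon V\to[0,1]$ have mean $\mu$. Define $g_w$ to be
$f\circ\iota_w-\mu$ on $A'$ and $0$ on $A\setminus A'$. Then
$\E_w\max_\xi|\hat g_w(\xi)|\le\eps$.
\item \textup{(Completeness)} There is a level-$n^\gamma$ pseudo-distribution on labels
$x_u\in\F_Q$ and $(y_w,z_w)\in\F_Q^2$ with the following property. Put
\[
\chi(u,a,s)=\Tr(ax_u)+s,\qquad\lambda_w(a,b,s)=\Tr(ay_w+bz_w)+s.
\]
If $\iota_w(\phi)$ lies over $u$, then $\chi(\iota_w(\phi))=\lambda_w(\phi)$ with
probability $1$ in the marginal on $\{u,w\}$.
\end{itemize}
\end{theorem}

Fix an integer $j\ge\max(3,5/\eps)$ and a prime $p\ge j^3$ with $p\equiv\pm2\pmod5$. Put
\[
\K=\F_{p^2},\qquad R=\lfloor3p^2/j^2\rfloor,\qquad Q=p^{4R}.
\]
Implied constants in this section may depend on $j$ and $p$.

\subsection{A code on the supersingular graph}

Let $E(v)$ denote the set of edges at a vertex $v$. Given subspaces
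$C_v\subseteq\F^{E(v)}$, their \emph{Tanner code} consists of the vectors in $\F^E$
whose restriction to every $E(v)$ lies in $C_v$.

\begin{proposition}\label{prop:code}
There are a finite field $\F\supseteq\K$ and an explicit infinite family of
$p^2$-regular bipartite graphs $G$, with $n$ vertices on each side and edge set $E$,
such that:
\begin{enumerate}
\item $G$ has girth $\Omega(\log n)$ and second singular value at most $3p$.
\item $G$ has an explicit proper edge coloring $\sigma\colon E\to\K$ and an explicit
partition $E=E_0\cup\dots\cup E_R$ with $|E_0|\le3jpn$.
\item There are subspaces $C_v\subseteq\F^{E(v)}$ of dimension at most $jp$ such that,
for each $c\ge1$, every vector in $\F^{E_c}$ extends to a word of their Tanner code.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $N=3q$ for a large prime $q$. The graph $G_N$ has degree $\Delta=p^2+1$. A
projective line has no nontrivial \'etale cover, so by Fact~\ref{fact:surface}(d) each
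curve of $Z$ at level $N$ maps isomorphically to one at level $3$. Hence $G_N$ is a
Galois cover of $G_3$ with group $\SL_2(\cO/q)$, and it has $n=\Theta(q^6)$ vertices on
each side.

\emph{Expansion.} The intersection matrix of the curves is the adjacency matrix of $G_N$
minus $2p$ times the identity. By the Hodge index theorem it has at most one positive
eigenvalue. So the second singular value of $G_N$ is at most $2p$.

\emph{Girth.} A cycle of length $g$ gives an element $\alpha\ne1$ of $\Gamma_N$ that
moves a vertex of the tree by distance $g$. Its reduced trace $t$ then satisfies
$t-2\in Np^{-g/2}\cO$. The algebra is totally definite, so $t\ne2$, and $|t-2|\le4$ at
both real places. Taking the norm to $\Q$ gives $N^2p^{-g}\le16$, that is,
$g\ge2\log_p(N/4)$.

\emph{Local codes.} For a component $C$ of $Z$ we have
$(p-1)\,\omega\cdot C=Z\cdot C=-2p+p^2+1$, so $\omega\cdot C=p-1$. Fix a basis of the
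fiber of $\omega^j$ at each crossing point at level $3$, and pull these bases back to
level $N$. Let $C_v$ be the space of values that the sections of $\omega^j$ on the curve
$v$ take at its $\Delta$ crossing points. It has dimension $j(p-1)+1\le jp$, and each of
its nonzero words has fewer than $jp$ zeros. All these spaces are copies of finitely
many spaces at level $3$. They are therefore defined over a finite field
$\F\supseteq\K$ that does not depend on $q$. Let $\cT$ be their Tanner code. Its
dimension is the same over $\F$ as over $\overline\F_p$.

\emph{Dimension.} The class $\omega$ is nef, because $(p-1)\omega\sim Z$ and $\omega$ is
positive on every component of $Z$. Also $\omega^2=\omega\cdot Z/(p-1)=2n$. Since
$(K_X-j\omega)\cdot\omega<0$, Serre duality gives $h^2(\omega^j)=0$. By Riemann--Roch,
\[
h^0(X_N,\omega^j)\ \ge\ \chi(\cO_{X_N})+\tfrac12j(j-2)\,\omega^2\ \ge\ j(j-2)n\ \ge\ j^2n/3.
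\]
Evaluation at the crossing points maps these sections into $\cT$. A section in the
kernel vanishes on every component of $Z$, since $\Delta>j(p-1)$. Dividing it by the
Hasse invariant gives a section of $\omega^{j-p+1}$. This section is zero, because
$j<p-1$ and $\omega$ is nef with $\omega^2>0$. Hence $\dim\cT\ge j^2n/3$.

\emph{Efficient construction.} The graph $G_3$ and its local codes are a finite amount of
data, which we build into the algorithm. A Galois cover of $G_3$ is described by one
element of $\SL_2(\cO/q)$ for each edge, so there are only $n^{O(1)}$ candidates. We try
them all and keep one that meets the three bounds above on expansion, girth and
dimension. Each bound can be tested in polynomial time. The rest of the proof uses only
these bounds and the local codes.

\emph{The partition.} Take a nonzero word of $\cT$. Let $x,y$ be the numbers of vertices
on the two sides at which it is locally nonzero. Its weight is at least
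$(\Delta-jp)\sqrt{xy}$ and at most $\Delta xy/n+2p\sqrt{xy}$. Therefore
$\sqrt{xy}\ge(\Delta-jp-2p)n/\Delta$, and the word has at most $(2j+2)pn\le3jpn$ zeros.
So every set of more than $3jpn$ edges contains an information set of $\cT$, meaning a
set of coordinates onto which $\cT$ projects bijectively.

Split the edges into $\Delta$ perfect matchings, delete one, and color the others by the
elements of $\K$. This gives $G$ and $\sigma$, and the second singular value grows by at
most $1$. Project each $C_v$ to the remaining edges. Remove information sets
$E_1,E_2,\dots$ from $E$ until at most $3jpn$ edges remain, and call the remainder
$E_0$. Each removed set has at least $j^2n/3$ edges, so there are at most $R$ of them.
Any unused $E_c$ is empty.
\end{proof}

\subsection{Equations with no nonzero approximate solution}

Call the two sides of $G$ points and lines. Identify $\F_Q$, as a $\K$-vector space,
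with the polynomials in $\K[Y]$ of degree less than $2R$. For $e\in E_c$ with $c\ge1$,
let $P_e=Y^{2c-1}-\sigma_eY^{2c-2}$. For $e\in E_0$, let $P_e=0$. Define
\[
M_ex=x+x(\sigma_e)P_e,\qquad\beta_e=\sigma_e^{2R}P_e.
\]
The map $M_e$ is invertible because $P_e(\sigma_e)=0$.

\begin{proposition}\label{prop:rank}
Give each point $u$ a label $(x_u,t_u)\in\F_Q\times\F_p$, and each line $v$ a label
$(y_v,z_v)\in\F_Q^2$. Then at most a $12/j^2$ fraction of the edges $e=(u,v)$ of $G$
satisfy both
\[
(x_u,t_u)\ne0\qquad\text{and}\qquad M_ex_u+t_u\beta_e=y_v+\sigma_ez_v.
\]
\end{proposition}

\begin{proof}
Put $\tilde x_u=x_u+t_uY^{2R}$. The equation then reads
$\tilde x_u(\sigma_e)P_e=y_v+\sigma_ez_v-x_u$. From the edges that satisfy both
conditions, discard those in $E_0$ and those with $\tilde x_u(\sigma_e)=0$. A nonzero
$\tilde x_u$ has at most $2R$ roots, so we discard at most $3jpn+2Rn$ edges. Let $S$ be
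the set that remains.

Let $\mathcal W\subseteq\F^E$ be the sum of the spaces $C_u$ over all points, and of the
spaces $C_v$ and $\sigma\cdot C_v$ over all lines. Here vectors are extended by zero,
and the product is coordinatewise. Then $\dim\mathcal W\le3jpn$.

Fix $c\ge1$ and a word $a$ of the Tanner code, and write $[\cdot]$ for the coefficient
of $Y^{2c-1}$. The vector
\[
e=(u,v)\ \longmapsto\ a_e\big([y_v]+\sigma_e[z_v]-[x_u]\big)
\]
lies in $\mathcal W$. Now $[P_e]$ is $1$ on $E_c$ and $0$ elsewhere. So on $S$ this
vector equals $a_e\tilde x_u(\sigma_e)$ for $e\in E_c$, and $0$ otherwise. The values of
$a$ on $E_c$ can be chosen freely, and $\tilde x_u(\sigma_e)\ne0$ on $S$. As $c$ and $a$
vary, these vectors therefore span $\F^S$. Hence $|S|\le\dim\mathcal W$.

The total is at most $6jpn+2Rn$ of the $p^2n$ edges, and $6j/p+2R/p^2\le12/j^2$.
\end{proof}

\subsection{Fooling $n^{\Omega(1)}$ levels of the hierarchy}

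A line of $G$ has $p^2$ points, while $Q$ points are needed to cover $A'$. So we glue
copies of $G$ along their lines. Let $\Theta$ be a set of representatives for the
additive cosets of $\K$ in $\F_Q$, and take one copy of $G$ for each $\theta\in\Theta$.
A \emph{gluing} matches the lines of each copy bijectively with one common set $W$.
Points of different copies remain distinct. The next lemma uses switching in the style
of Erd\H{o}s and Sachs~\cite{ES} and Kun~\cite{Kun}.

\begin{lemma}\label{lem:glue}
A gluing of girth $\Omega(\log n)$ can be found in polynomial time.
\end{lemma}

\begin{proof}
Start with any gluing, and let $g$ be its girth. Suppose that $g$ is less than the girth
of $G$ and that $Q^{g+1}<n$. A cycle $C$ of length $g$ must then pass from some copy
$\theta$ to another copy at a line $w$. All degrees are at most $Q$, so some line $w'$
is at distance more than $g$ from $w$. Exchange the edges of copy $\theta$ at $w$ with
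those at $w'$. This destroys $C$.

Consider a cycle of length at most $g$ in the new graph. Say that it \emph{switches} at
$w$ or $w'$ if exactly one of its two edges there belongs to copy $\theta$. If it
switches once, its edges form a walk from $w$ to $w'$ in the old graph, which is
impossible. If it switches twice, it splits into two arcs. In the old graph each arc is
either such a walk or a closed trail shorter than $g$, which is again impossible. So it
does not switch, and its edges already formed a cycle of length $g$.

Each exchange thus lowers the number of cycles of length $g$ and creates no shorter
one. There are $O(nQ^g)\le n^{O(1)}$ such cycles, so the process stops after
polynomially many steps.
\end{proof}

\paragraph{Construction.}
Let $U$ be the set of points of this gluing. An edge $e$ of copy $\theta$ keeps its
$M_e$ and $\beta_e$, and receives the \emph{slope} $\tau_e=\theta+\sigma_e$. At every
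line, each element of $\F_Q$ is the slope of exactly one edge. For $(a,b,s)\in A'$, let
$e=(u,w)$ be the edge at $w$ of slope $b/a$, and set
\[
\iota_w(a,b,s)=\big(u,\ M_e^*a,\ s+\Tr(a\beta_e)\big).
\]
This is a bijection from $A'$ to the vertices over the points of $w$. Whenever
\begin{equation}\label{eq:edge}
M_ex+t\beta_e=y+\tau_ez
\end{equation}
with $t\in\F_p$, we have for all $a$ and $s$ that
\begin{equation}\label{eq:pairing}
\Tr(M_e^*a\cdot x)+t\big(s+\Tr(a\beta_e)\big)=\Tr(ay+a\tau_ez)+ts.
\end{equation}

\paragraph{Soundness.}
Let $g_u(a,s)=f(u,a,s)-\mu$ for $a\ne0$, and let $g_u(0,s)=0$. Index the functionals on
$\F_Q\times\F_p$ by pairs $(x,t)$, acting as $\Tr(ax)+ts$. Index those on $A$ by triples
$(y,z,t)$, acting as $\Tr(ay+bz)+ts$. Substituting $b=a\tau_e$ and
using~\eqref{eq:pairing} gives
\begin{equation}\label{eq:fourier}
\hat g_w(y,z,t)=\E_{e=(u,w)}\hat g_u(x_e,t),
\end{equation}
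where $x_e$ is the unique solution $x$ of~\eqref{eq:edge}.

First take the zero functional. Then $\hat g_w(0)$ is the average of $\hat g_u(0)$ over
the points of $w$. The function $u\mapsto\hat g_u(0)$ is bounded by $1$ and has mean
zero. Within one copy of $G$, its average over a random line differs from its average
over the copy by at most $3/p$ in $L^2$, by the singular value bound. Every line takes
equally many points from each copy, so $\E_w|\hat g_w(0)|\le3/p$.

Next, for each $w$ choose a nonzero $(y_w,z_w,t_w)$ that maximizes $|\hat g_w|$, and
define $x_e$ from it. Let $E^*$ be the set of edges $e=(u,w)$ with $(x_e,t_w)\ne0$. An
edge outside $E^*$ has $t_w=0$ and $y_w+\tau_ez_w=0$, so each line has at most one such
edge.

Give each point $u$ the label $(x,t)$ with probability $|\hat g_u(x,t)|^2$, and the
label $0$ with the remaining probability. Parseval's identity shows that this is
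possible. Apply Proposition~\ref{prop:rank} to copy $\theta$, with the line labels
$(y_w+\theta z_w,z_w)$. An edge $e\in E^*$ meets both conditions of the proposition
whenever $u$ receives $(x_e,t_w)$. Averaging over the labels and the copies gives
\[
\E_e\big[\mathbf 1_{E^*}(e)\,|\hat g_u(x_e,t_w)|^2\big]\le12/j^2.
\]
By~\eqref{eq:fourier} and Cauchy--Schwarz,
\[
\E_w\max_\xi|\hat g_w(\xi)|\le\frac3p+\frac1Q+\frac{\sqrt{12}}j\le\frac5j\le\eps.
\]

\paragraph{Completeness.}
Consider the affine system $M_ex_u-y_w-\tau_ez_w=-\beta_e$, with one equation for each
edge $e=(u,w)$. This is~\eqref{eq:edge} with $t=1$. By~\eqref{eq:pairing}, the equation
on $e$ implies $\chi(\iota_w(\phi))=\lambda_w(\phi)$ for all $\phi$ mapped over $u$. It
remains to check the hypothesis of Lemma~\ref{lem:sos}.

Write a nonzero combination as $(h_e)$ with $h_e\in\F_Q$, acting through the trace, and
consider the subgraph formed by the edges with $h_e\ne0$. The form $\partial h$ is
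independent of a point $u$ exactly when $\sum_{e\ni u}M_e^*h_e=0$. For a point of the
subgraph this requires degree at least $2$. The form is independent of a line $w$
exactly when $\sum_{e\ni w}h_e=\sum_{e\ni w}\tau_eh_e=0$. The slopes are distinct, so
for a line of the subgraph this requires degree at least $3$. Hence the subgraph has at
most $|\partial h|+|h|/2+|h|/3$ nodes.

If $|\partial h|<|h|/12$, the subgraph has fewer than $11|h|/12$ nodes, and its average
degree exceeds $24/11$. With $g$ the girth of the gluing, the bound of~\cite{AHL} then
gives
\[
|h|>\kappa:=(13/11)^{\lfloor(g-1)/2\rfloor}=n^{\Omega(1)}.
\]
So Lemma~\ref{lem:sos} applies with this $\kappa$, and Theorem~\ref{thm:main} is
proved.\qed

\section{Integrality gaps}\label{sec:gaps}

We apply Theorem~\ref{thm:main} with a small $\eps$, and use the substitution principle
of Section~\ref{sec:sos}. Note that for \emph{every} labeling, each color class of
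$\chi$ has exactly $|V|/p$ vertices, because of the coordinate $s$. We call $(a,b)$ the
\emph{position} of $(a,b,s)\in A$.

\begin{proof}[Proof of Theorem~\ref{thm:hypergraph}]
The hyperedges are the triples $(\iota_w(\phi),\iota_w(\psi),\iota_w(\phi+\psi))$ for
which $\phi,\psi,\phi+\psi$ lie in $A'$ and have distinct positions. Since $\lambda_w$
is linear, $\chi$ gives the second item.

For the first item, let $\mu_i$ be the density of $S_i$. Extend
$\mathbf 1_{S_i}\circ\iota_w$ to $A$ by the value $\mu_i$, and draw $\phi,\psi$
uniformly from $A$. This changes the expected product of the three functions by at most
$4/Q\le4\eps$. Now replace the functions by the constants $\mu_i$, one at a time.
By~\eqref{eq:cut}, after a linear change of variables, each step costs at most $\eps$ on
average over $w$. The total error is at most $7\eps$, and we rescale $\eps$.
\end{proof}

\subsection{Grids}

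Fix $r$. A \emph{grid} is a tuple $(w,\phi_1,\dots,\phi_r,\psi_1,\dots,\psi_r)$, with
$\phi_i,\psi_k\in A$, whose $r^2$ sums $\phi_i+\psi_k$ lie in $A'$ and have distinct
positions. Its vertices are the $\iota_w(\phi_i+\psi_k)$. Let $\cH$ be the set of grids.
The linear maps of $A$ that preserve $A'$ and equality of positions act transitively on
$A'$. Hence all vertices lie in the same number of grids.

\begin{lemma}\label{lem:count}
If $f\colon V\to[0,1]$ has mean $\mu$, then
$\big|\E_{H\in\cH}\prod_{v\in H}f(v)-\mu^{r^2}\big|\le3r^4\eps$.
\end{lemma}

\begin{proof}
Extend $f\circ\iota_w$ by $\mu$ and drop the conditions on the tuple, at a cost of at
most $2r^4/Q$. Replace the $r^2$ factors by $\mu$, one at a time. To treat the factor
$(i,k)$, fix everything except $\phi_i$ and $\psi_k$. Each other factor depends on at
most one of these two, so~\eqref{eq:cut} bounds the average cost of the step by $\eps$.
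\end{proof}

Let $\delta\le1/4$ be a positive multiple of $1/p$, and put $c=\delta^{2r}$. Given a
labeling, call a grid \emph{marked} if all $2r$ values $\lambda_w(\phi_i)$ and
$\lambda_w(\psi_k)$ lie in $\{0,\dots,\delta p-1\}$. Call a vertex \emph{marked} if its
color lies in $\{0,\dots,2\delta p-1\}$. The definition of a grid places no condition on
the coordinates $s$. So for every labeling, exactly a $c$ fraction of the grids of each
line are marked, and exactly a $2\delta$ fraction of the vertices over each point. Under
the pseudo-distribution, every vertex of a marked grid is marked. No actual pair of sets
comes close to this behavior.

\begin{claim}\label{claim:sparse}
Let $\delta=\lfloor2^{-r-7}p\rfloor/p$, and let $\eps$ be small enough in terms of $r$.
Suppose that $f'\colon\cH\to[0,1]$ has mean at most $2c$ and $f\colon V\to[0,1]$ has
mean at most $4\delta$. Then $\E_H\E_{v\in H}f'(H)f(v)\le8c/r$.
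\end{claim}

\begin{proof}
Put $\nu=4\delta$. The function $\nu+(1-\nu)f$ has mean at most $2\nu$, and it is at
least $\nu^{1-f}$ by convexity. If $f$ averages more than $3/r$ on $H$, the product of
this function over $H$ is at least $\nu^{r^2-3r}$. By Lemma~\ref{lem:count}, the
fraction of such grids is at most
\[
2^{r^2}\nu^{3r}+3r^4\eps\,\nu^{-r^2}\le c/r+c/r.
\]
The first term is bounded using $\delta\le2^{-r-7}$. For the second, $p\ge1/\eps$ gives
$\delta\ge2^{-r-8}$, and we take $\eps$ small. The remaining grids contribute at most
$2c\cdot3/r$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:gaps}}

Each relaxation below has one Boolean variable for each vertex, and the size conditions
are imposed as polynomial constraints. Each graph has size $n^{O(1)}$.

\paragraph{Densest $k$-Subgraph.}
Take $r\ge8C$, with $\delta$ and $\eps$ as in Claim~\ref{claim:sparse}. In the incidence
graph between $\cH$ and $V$, replace each grid by $2\delta|V|$ copies and each vertex by
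$c|\cH|$ copies. Join all copies of incident pairs, and put $k=4c\delta|\cH||V|$.

The marked copies always number exactly $k/2$ on each side. Under the
pseudo-distribution they span a $c$ fraction of the edges. An actual set of $k$ vertices
has density at most $2c$ on the first side and $4\delta$ on the second. By
Claim~\ref{claim:sparse} it spans at most an $8c/r$ fraction of the edges. The gap is at
least $r/8\ge C$.

\paragraph{Maximum Balanced Biclique.}
Take $r=15$ and $\delta=\lfloor p/4\rfloor/p$, so that $c\ge25^{-15}$. Put
$c'=1-2\delta\ge1/2$. By Lemma~\ref{lem:count}, for small $\eps$, a vertex set of
density at least $1/4$ is avoided by at most a $(3/4)^{225}+3r^4\eps\le c/2$ fraction of
the grids.

Place expanders with normalized second singular value at most $c/4$ on $W$ and on $U$,
and let $T=\lceil\log n\rceil$. A \emph{left walk} is a walk through $T$ lines, with a
grid chosen in each. A \emph{right walk} is a walk through $T$ points, with a vertex
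chosen over each. These are walks in tensor products of the expanders with complete
graphs with loops, which obey the same singular value bound. Let $n_L,n_R\le n^{O(1)}$
be their numbers. Join a left walk to a right walk if no grid of the first contains a
vertex of the second. Replace each left walk by $c'^{\,T}n_R$ copies and each right walk
by $c^Tn_L$ copies, and put $k=(cc')^Tn_Ln_R$.

Select the left walks whose grids are all marked, and the right walks whose vertices are
all unmarked. For every labeling this selects exactly $k$ copies on each side. Under the
pseudo-distribution no nonadjacent left--right pair is selected. Each variable depends
on at most $T$ labels, so $n^{\Omega(1)}$ levels cannot refute a $k\times k$ biclique.

In an actual biclique, the grids that occur on the left avoid the vertices that occur on
the right. So either those grids have density at most $c/2$, or those vertices have
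density at most $1/4\le c'/2$. By the bound on walks, one side has at most $(3/4)^Tk$
copies. The gap is at least $(4/3)^T=n^{\Omega(1)}$.

\paragraph{Minimum Bisection.}
Take $r=32$, with $\delta$ and $\eps$ as in Claim~\ref{claim:sparse}. Let the incidence
graph have $m$ edges, and let $D=m/|V|\ge p^2$ be the degree of each $v\in V$. For small
$\eps$ we can choose $\rho$ with $\rho D$ an integer and
$c/(2\delta)\le\rho\le5c/(8\delta)$. Put $B=2m+2|V|+2$.

Enlarge each grid to a clique of size $B$, keeping its edges to $V$ at one
representative. Add a clique $I$ of size $3|\cH|B$, a clique $O$ of size $(2+2c)|\cH|B$,
and $|V|$ isolated vertices. Join each $v\in V$ to $(1-\rho)D$ vertices of $I$.

At most $2m$ edges lie outside the cliques, so an optimal bisection splits no clique.
The sizes then force it to separate $I$ from $O$, and to put exactly $c|\cH|$ grids with
$I$. Let $x$ be the fraction of $V$ on the side of $I$. Let $\eta\le c$ be the fraction
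of incidences inside that side. The cut has size
\[
m\big((c-\eta)+(x-\eta)+(1-\rho)(1-x)\big)=m\,(c_0+\rho x-2\eta),\qquad c_0=1+c-\rho.
\]
If $x\le4\delta$, then $\eta\le c/4$ by Claim~\ref{claim:sparse}. If $x>4\delta$, then
$\rho x\ge2c\ge2\eta$. In both cases the cut has size at least $m(c_0-c/2)$.

For the SoS solution, put the marked grids, the marked vertices and $(1-2\delta)|V|$
isolated vertices with $I$. This is a bisection for every labeling. It has $x=2\delta$
and $\pE\,\eta=c$, so its value is at most $m(c_0-3c/4)$. Since $c_0\le2$, the gap is at
least $1+c/8$.\qed

\appendix

\section{Proof of Lemma~\ref{lem:sos}}\label{app:sos}

Call a combination $h$ \emph{short} if $|h|\le\kappa/2$ and $|\partial h|\le2d$. The
hypothesis has two consequences for short $h$ and $h'$. First, if
$\partial h=\partial h'$, then $h=h'$. Second, if $|\partial(h\pm h')|\le2d$, then
$|h\pm h'|\le24d\le\kappa/2$, so $h\pm h'$ is short.

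The characters $\zeta^\alpha$ with $|\alpha|\le2d$ form a basis for the span of the
functions of at most $2d$ labels. Set $\pE\,\zeta^\alpha=\zeta^{b(h)}$ if
$\alpha=\partial h$ for a short $h$, and $\pE\,\zeta^\alpha=0$ otherwise. This is well
defined by the first consequence, and $\pE\,1=1$.

Among forms with $|\alpha|\le d$, write $\alpha\sim\alpha'$ if
$\alpha-\alpha'=\partial h$ for a short $h$. By the second consequence this is an
equivalence relation. Choose a representative $\alpha_0$ in each class, and write
$\alpha-\alpha_0=\partial h_\alpha$ with $h_\alpha$ short. The matrix
$(\pE\,\zeta^{\alpha-\alpha'})$ vanishes between different classes. Within a class its
entries are $\zeta^{b(h_\alpha)}\overline{\zeta^{b(h_{\alpha'})}}$. It is therefore
positive semidefinite, and $\pE$ is a level-$d$ pseudo-distribution.

Finally, fix at most $d$ nodes and an equation involving only them. Every combination
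$h$ supported on that equation is short, so $\pE\,\zeta^{\partial h-b(h)}=1$. The
marginal is a probability distribution, so $\partial h=b(h)$ holds with probability
$1$. As this is true for all such $h$, the equation holds with probability $1$.\qed

\end{document}
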